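# Large-time behavior of Hamilton–Jacobi equations without convexity

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $H$ be any continuous coercive Hamiltonian on a compact manifold or a finite network, and let $c$ be its critical value. We prove that all solutions of $u_t+\psi(H(x,Du))=0$, with $\psi$ increasing, converge to steady states, unless the germ of $\psi$ at $c$ is one of at most countably many, up to affine changes. Countability is optimal. It follows that large-time convergence is generic among nonconvex Hamiltonians, in every dimension and every $C^k$ topology. On trees, convergence always holds. On the circle, every solution is asymptotically stationary or time-periodic, and we characterize the $C^2$ Hamiltonians for which convergence fails. It never fails for real-analytic ones.

## 1. Introduction

### Known results

For a coercive Hamiltonian on a compact space there is a unique constant $c$ for which $H(x,Dv)=c$ is solvable [LPV]. The large-time problem asks whether $u(\cdot,t)+ct$ converges for every solution of
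$$u_t+H(x,Du)=0. \tag{E}$$

Convergence was proved by Namah and Roquejoffre [NR] under a structural condition, and by Fathi [F] for strictly convex $H$; see also [DS]. Barles and Souganidis [BS] reached some nonconvex Hamiltonians. Their conditions were refined by Barles, Ishii and Mitake [BIM], and extended to boundary problems in [BM]. These conditions are forms of strict convexity near the level $c$. With $c=0$, a typical one is
$$H(x,p)\le0,\quad H(x,q)\ge\eta\quad\Longrightarrow\quad H(x,p+\theta(q-p))>\theta\eta$$
for small $\eta>0$ and $\theta-1>0$. Tran [T] treats further nonconvex equations under additional assumptions. Some assumption is needed, since $\sin(x-t)$ solves $u_t+|u_x+2|-2=0$ [BS].

On the circle, the asymptotics are known for $x$-independent continuous $H$ (Panov [Pa]) and for time-periodic strictly convex $H$ (Bernard and Roquejoffre [BR]). On networks, Pozza [Po] studied convex Hamiltonians with flux limiters, using the Lax–Oleinik formula.

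To my knowledge, no convergence theorem was available for general coercive $H(x,p)$, either for generic $H$ or on an interval.

### Setting

The space $X$ is either a closed connected Riemannian manifold or a *network*, that is, a compact connected metric graph with finitely many edges. The Hamiltonian is continuous, and $H(x,p)\to\infty$ uniformly as $|p|\to\infty$. On a network each edge $e$ has its own Hamiltonian $H_e$, and these are unrelated.

Near a vertex $z$, we use the distance from $z$ as the coordinate on each incident edge, and write $p=(p_e)$ for the vector of derivatives. The vertex condition is $B_z(-u_t,p)=0$. We assume that $B_z$ is continuous and that
$$B_z(a',p')<B_z(a,p)\quad\text{whenever } a'>a\text{ and }p_e'>p_e\text{ for all }e. \tag{1}$$
We also assume $B_z(R_0,R_0,\dots,R_0)\le0$ for some $R_0>0$. Examples are:

- Kirchhoff and Neumann conditions [LS], with $B_z=\beta-\sum_e p_e$;
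- dynamic conditions [IM], with $B_z=f(p)-a$ and $f$ nonincreasing;
- flux limiters, with $B_z=c_z-a$;
- state constraints, with $B_z=-\exp(a+\sum_ep_e)$.

Away from vertices put $F_*(x,a,p)=F^*(x,a,p)=H(x,p)-a$. At a vertex $z$, let $F_*$ and $F^*$ be the minimum and the maximum of the numbers $B_z(a,p)$ and $H_e(z,p_e)-a$. Test functions on a network are continuous, and $C^1$ on each closed edge.

A function $U(x)$ is an *$a$-subsolution* if $F_*(x,a,D\varphi)\le0$ at local maxima of $U-\varphi$. It is an *$a$-supersolution* if $F^*(x,a,D\varphi)\ge0$ at local minima. There is a unique $c$ for which a $c$-solution exists (see §2).

For an increasing homeomorphism $\psi$ of $\mathbb R$, consider
$$u_t+\psi(H(x,Du))=0. \tag{E$_\psi$}$$
Its sub- and supersolutions are defined by the same inequalities, with $a=\psi^{-1}(-\varphi_t)$. Thus Kirchhoff conditions are unchanged, and a flux limiter $c_z$ becomes $\psi(c_z)$. For $\psi=\mathrm{id}$ we recover (E). The vertex conditions in [Po] directly imply ours with $B_z=c_z-a$.

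Sub- and supersolutions are Lipschitz unless stated otherwise. We call (E$_\psi$) **convergent** if $u(\cdot,t)+\psi(c)t$ converges uniformly for every solution $u$ on $X\times[0,\infty)$. The limit is then a $c$-solution. Convergence passes to uniform limits of solutions, which covers continuous initial data in the usual way (see [BIM, §2]).

### Results

Call $\psi_1$ and $\psi_2$ *equivalent* if $\psi_1=\kappa\psi_2+\kappa'$ near $c$, for some constants $\kappa>0$ and $\kappa'$.

**Theorem A.** *For every $X$, $H$ and $(B_z)$ as above, the maps $\psi$ for which* (E$_\psi$) *is not convergent lie in at most countably many equivalence classes.*

*Conversely, for any sequence $(\psi_j)$ there is an $H$ on $\mathbb T^2$, with $c=0$, such that no* (E$_{\psi_j}$) *is convergent.*

**Corollary.**

1. *If $\chi$ is Lipschitz and is not affine on any neighborhood of $c$, then* (E$_\psi$) *with $\psi=\mathrm{id}+\varepsilon\chi$ is convergent for all but countably many small $\varepsilon$.*
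2. *If $X$ is a manifold and $H>0$, then $u_t+H(x,Du)^\alpha=0$ is convergent for all but countably many $\alpha>0$.*
3. *Let $0\le k\le\infty$, and let $H_0\in C^k(\mathbb T^n\times\mathbb R^n)$ be coercive. Then* (E) *with $H=H_0+W$ is convergent for a dense $G_\delta$ set of $W\in C_b^k(\mathbb T^n\times\mathbb R^n)$.*

**Theorem B.** *If $X$ is a tree, for example an interval, then* (E) *is convergent for every $H$ and all vertex conditions as above.*

On the circle $\mathbb T=\mathbb R/\mathbb Z$, let $\overline H(q)$ be the effective Hamiltonian, that is, the critical value of $H(x,q+p)$.

**Theorem C.** *Let $X=\mathbb T$.*

1. *Suppose* (E) *is not convergent. Then there is $T\ne0$ such that $\overline H(q)=c+q/T$ near $q=0$. For every solution $u$ there is a $|T|$-periodic solution $U$ of $U_t+H(x,U_x)=c$ such that $u+ct-U\to0$ uniformly as $t\to\infty$.*
2. *Let $H\in C^2$. Then* (E) *is not convergent if and only if there are $T\neq0$, $a_0>0$ and $P\in C^2(\mathbb T\times(c-a_0,c+a_0))$ with*
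$$H(x,P(x,a))=a,\qquad \int_0^1P(x,a)\,dx=T(a-c). \tag{2}$$
3. *Equation* (E) *is convergent if $H$ is real-analytic. It is also convergent if $H\in C^2$ and $H_p(x,0)\equiv0$, for instance if $H$ is even in $p$.*

Condition (2) describes an annulus of periodic Hamiltonian orbits that are graphs and all have the same period. Since $\overline{\psi\circ H}=\psi\circ\overline H$, part 1 shows that the circle has at most one exceptional class in Theorem A. That class is determined by the local inverse of $\overline H$.

For a given $H$ in higher dimension, Theorem A does not decide whether $\psi=\mathrm{id}$ is exceptional. In that respect it complements the criteria of [BS, BIM].

**Remark.** Cycles can obstruct convergence even for convex, strictly quasiconvex, superlinear Hamiltonians. On the cycle $\mathbb R/2\mathbb Z$ with two edges, take $H(p)=|p+1|-1+((|p|-2)^+)^2$ and the minimal flux limiters $c_z=-1$. Then $\varepsilon\sin\pi(x-t)$ is a solution for small $\varepsilon$. So Theorem 5.1 of [Po], as stated in the arXiv version, needs an additional hypothesis on networks with cycles.

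### Method

If convergence fails, there is a nonstationary almost periodic solution, which we call a wave. To prove Theorem A, we compare waves $u,v$ of two different equations at two independent times. The function $\max_x(u(x,t)-v(x,s))$ satisfies a Hamilton–Jacobi inequality in $(t,s)$ in which $H$ no longer appears. A Liouville theorem for this inequality shows that $u$ and $v$ are far apart, and separability of $C(X)$ finishes the proof.

For Theorems B and C, we show that every wave carries a front that cannot turn back.

## 2. Comparison and waves

We freely use the stability of viscosity sub- and supersolutions under uniform limits, and under suprema and infima respectively. The vertex argument in the first lemma is due to Lions and Souganidis [LS].

**Lemma 1.** *Let $U$ be an $a$-subsolution and $V$ a $b$-supersolution near $x_0$. If $U-V$ has a local maximum at $x_0$, then $b\le a$.*

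*Proof.* If $x_0$ is not a vertex, maximize $U(x)-V(y)-|x-y|^2/\varepsilon-|x-x_0|^2$ locally in a chart. The resulting gradients are bounded. In the limit we get $p$ with $b\le H(x_0,p)\le a$.

Now let $x_0=z$ be a vertex, normalize $U(z)=V(z)=0$, and suppose $a<b$. On each incident edge, let $I_e$ and $J_e$ be the intervals of limit points of $U(x)/x$ and $V(x)/x$ as $x\downarrow0$.

We claim that $H_e(z,\cdot)\le a$ on $I_e$. If $p$ is interior to $I_e$, then $U-px$ has local maxima accumulating at $0$, so $H_e(z,p)\le a$. The endpoints follow by continuity. If $I_e=\{p\}$, then $U(\varepsilon x)/\varepsilon\to px$, and the claim follows by stability. Likewise $H_e(z,\cdot)\ge b$ on $J_e$.

Thus $I_e$ and $J_e$ are disjoint, and $U\le V$ gives $\max I_e<\min J_e$. Strictly between these two numbers choose $r_e<r_e'$ at which $a<H_e(z,\cdot)<b$. The slopes $r$ test $U$ from above, so $B_z(a,r)\le0$. The slopes $r'$ test $V$ from below, so $B_z(b,r')\ge0$. This contradicts (1). ∎

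Lemma 1 gives the uniqueness of $c$. Existence follows as in [LPV]. Take $R\ge R_0$ such that $H\ge-R$ everywhere and $H\le R$ for $|p|\le R_0$. Consider the discounted problem for $w$, in which $a$ is replaced by $-\lambda w(x)$.

The constant $R/\lambda$ is a supersolution. The constant $-R/\lambda$ is a subsolution, because at a vertex the test slopes are nonnegative, and either some $p_e\le R_0$ or $B_z(R,p)\le0$. Continuous subsolutions between these constants satisfy $H\le R$, so they are equi-Lipschitz. Perron's method gives a solution $w_\lambda$. Along a sequence $\lambda\to0$, the functions $-\lambda w_\lambda$ tend to a constant $c$, and $w_\lambda-\min w_\lambda$ tends to a $c$-solution.

**From now on $c=0$ and $\psi(0)=0$.** This is achieved by translating $a$ and $\psi$, and adding $\psi(c)t$ to $u$.

**Lemma 2.** *Let $u$ solve* (E$_{\psi_1}$) *and $v$ solve* (E$_{\psi_2}$)*. Suppose $\theta\in C^2$ and $u(x,t)-v(x,s)-\theta(t,s)$ has a local maximum at $(x_0,t_0,s_0)$, with $t_0,s_0$ interior times. Then, at $(t_0,s_0)$,*
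$$\psi_2^{-1}(\theta_s)\le\psi_1^{-1}(-\theta_t).$$

*Proof.* Call the left side $b$ and the right side $a$. Replace $\theta$ by a quadratic upper bound $\alpha(t)+\beta(s)$ with the same value and gradient at $(t_0,s_0)$, chosen so that the maximum is strict in $(t,s)$. For small $\rho>0$ set
$$U(x)=\max_{|t-t_0|\le\rho}\,(u(x,t)-\alpha(t)),\qquad V(x)=\min_{|s-s_0|\le\rho}\,(v(x,s)+\beta(s)).$$
Then $U-V$ has a local maximum at $x_0$, and the optimal times tend to $t_0,s_0$ as $x\to x_0$.

If $\varphi$ tests $U$ from above near $x_0$, then $\varphi+\alpha$ tests $u$ from above at an optimal time. Hence, for each $\eta>0$, $U$ is an $(a+\eta)$-subsolution near $x_0$. Similarly $V$ is a $(b-\eta)$-supersolution near $x_0$. Apply Lemma 1 and let $\eta\to0$. ∎

**Lemma 3.** *Let $u,v$ solve the same equation, let $O\subset X$ be open, and let $\varepsilon\ge0$. The maximum of $u-v-\varepsilon t$ over $\overline O\times[t_0,t_1]$ is attained where $t=t_0$ or $x\in\partial O$. In particular, $\max_x(u-v)(x,t)$ is nonincreasing in $t$.*

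*Proof.* Otherwise take $\theta=\varepsilon t+\eta/(t_1-t)+(t-s)^2/\kappa$, with $\eta$ small and then $\kappa$ small. The function $u(x,t)-v(x,s)-\theta$ has an interior maximum. Lemma 2 gives $\theta_t+\theta_s\le0$ there, which is false. ∎

A bounded continuous function on $\mathbb R$ or $\mathbb R^2$, with values in a Banach space, is *almost periodic* if its translates are precompact in the uniform norm. An almost periodic function on $\mathbb R$ returns arbitrarily close to each of its values as $t\to\pm\infty$. In particular, a monotone one is constant.

A **wave** is a solution on $X\times\mathbb R$ such that $t\mapsto u(\cdot,t)\in C(X)$ is almost periodic and nonconstant. For a wave, Lemma 3 shows that
$$d(h)=\max_x\,\big(u(x,t+h)-u(x,t)\big)$$
does not depend on $t$. The function $d$ is almost periodic, and we define the *amplitude*
$$A(u)=\sup_{h\in\mathbb R}d(h)=\sup_{h\ge0}d(h)>0.$$

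The next lemma is a classical property of contraction semigroups [DaS]. We write $u(t)=u(\cdot,t)$, and $\|\cdot\|$ for the norm of $C(X)$.

**Lemma 4.** *If a solution $u$ does not converge, then $u(\cdot,t_n+\cdot)$ converges locally uniformly to a wave, for some $t_n\to\infty$.*

*Proof.* Comparison with a $0$-solution shows that $u$ is bounded. By Arzelà–Ascoli, some sequence of translates converges to a solution $U$ on $X\times\mathbb R$.

By Lemma 3, $\|u(t+h)-u(t+h')\|$ has a limit as $t\to\infty$. Hence $\|U(t+h)-U(t+h')\|=\|U(h)-U(h')\|$ for all $t$. Since $\{U(h):h\in\mathbb R\}$ is precompact, $U$ is almost periodic. If $U$ were stationary, $\|u(t)-U\|$ would decrease to $0$. ∎

## 3. Proof of Theorem A

### A Liouville theorem

**Lemma 5.** *Let $G$ be Lipschitz with $G(0)=0$. Suppose that*
$$m_\tau+G(m_r)\le0\quad\text{on }\mathbb R^2$$
*has a nonconstant almost periodic viscosity subsolution $m$. Then there is $\sigma\in\mathbb R$ such that $G(\lambda)\le\sigma\lambda$ for all small $|\lambda|$.*

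*Proof.* Put
$$\sigma_+=\limsup_{\lambda\downarrow0}\frac{G(\lambda)}\lambda,\qquad \sigma_-=\liminf_{\lambda\uparrow0}\frac{G(\lambda)}\lambda.$$
If $\sigma_+<\sigma_-$, any $\sigma$ strictly between them works. Otherwise choose $\sigma\in[\sigma_-,\sigma_+]$. Replacing $m$ by $m(\tau,r+\sigma\tau)$ and $G$ by $G(\lambda)-\sigma\lambda$, we may assume $\sigma=0$. Then
$$\limsup_{\varepsilon\downarrow0}\,G(\varepsilon q)/\varepsilon\ge0\qquad\text{for every }q\in\mathbb R. \tag{3}$$
Let $\mu(r)=\sup_\tau m(\tau,r)$. This function is almost periodic.

*Step 1: $\mu$ is not constant.* We use propagation of maxima, in the spirit of Bony [Bo]. Suppose $\mu\equiv M$. After a translation, $m(0,0)<M$.

Choose $\tau_n$ such that $m(\tau_n,0)\to M$ and $m(\tau_n+\cdot,\cdot)$ converges uniformly, say to $m^*$. Then $m^*\le M$ is a subsolution and $m^*(0,0)=M$. Also $\inf_\tau m^*(\tau,0)=\inf_\tau m(\tau,0)<M$. By almost periodicity, $m^*(\tau_0,0)<M$ for some $\tau_0<0$.

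Let $Z=\{m^*=M\}\cap\{\tau\ge\tau_0\}$. For large $K$, the function $-\tau-Kr^2$ is negative on $Z\cap\{\tau=\tau_0\}$, and it vanishes at $(0,0)\in Z$. So it attains its maximum over $Z$ at a point $y_0$ with $\tau>\tau_0$. Writing $y=(\tau,r)$, set
$$\zeta(y)=-\tau-Kr^2-|y-y_0|^2.$$

Let $y_\varepsilon$ maximize $m^*+\varepsilon\zeta$ on $\{\tau\ge\tau_0\}$. Then $\zeta(y_\varepsilon)\ge\zeta(y_0)$, so $y_\varepsilon$ is bounded and $m^*(y_\varepsilon)\to M$. Hence $y_\varepsilon\to y_0$. For small $\varepsilon$, the subsolution inequality gives
$$-\varepsilon\zeta_\tau(y_\varepsilon)+G(-\varepsilon\zeta_r(y_\varepsilon))\le0.$$
Put $q=-\zeta_r(y_0)$. Since $\zeta_\tau(y_0)=-1$ and $G$ is Lipschitz, we obtain $\limsup G(\varepsilon q)/\varepsilon\le-1$. This contradicts (3).

*Step 2.* Since $\mu$ is almost periodic and nonconstant, there are $r_1<r_2<r_3$ with $\mu(r_2)>\max(\mu(r_1),\mu(r_3))$. For small $|\lambda|$ and all sufficiently small $\eta>0$, the function
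$$m(\tau,r)-\lambda r-\eta\sqrt{1+\tau^2}$$
attains its maximum over $\mathbb R\times[r_1,r_3]$ in the interior. Thus $G(\lambda)\le\eta$. Letting $\eta\to0$ gives $G(\lambda)\le0$. ∎

### Separation of waves

**Proposition 6.** *Let $u$ and $v$ be waves of* (E$_{\psi_1}$) *and* (E$_{\psi_2}$)*, where $\psi_1$ and $\psi_2$ are not equivalent. Then*
$$\max(A(u),A(v))\le2\|u(0)-v(0)\|.$$

*Proof.* Define $G$ by
$$G(\psi_1(a)+\psi_2(a))=\psi_1(a)-\psi_2(a).$$
Since both $\psi_i$ increase, $G$ is $1$-Lipschitz, and $G(0)=0$. The function
$$m(\tau,r)=\max_x\,\big(u(x,\tau-r)-v(x,\tau+r)\big)$$
is almost periodic on $\mathbb R^2$.

Let a smooth $\theta$ touch $m$ from above, and use also the coordinates $t=\tau-r$, $s=\tau+r$. By Lemma 2,
$$\theta_t=-\psi_1(a_1),\qquad\theta_s=\psi_2(a_2),\qquad\text{with } a_2\le a_1.$$
Hence $\theta_r=\psi_1(a_1)+\psi_2(a_2)$ equals $\psi_1(a)+\psi_2(a)$ for some $a\in[a_2,a_1]$. It follows that
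$$\theta_\tau=\psi_2(a_2)-\psi_1(a_1)\le\psi_2(a)-\psi_1(a)=-G(\theta_r).$$
So $m_\tau+G(m_r)\le0$. The function $\widetilde m$ obtained by exchanging $u$ and $v$ satisfies the same inequality with $-G$ in place of $G$.

Suppose both $m$ and $\widetilde m$ are nonconstant. Lemma 5 gives $\sigma'\lambda\le G(\lambda)\le\sigma\lambda$ for small $\lambda$ of both signs, which forces $G(\lambda)=\sigma\lambda$. Then $(1-\sigma)\psi_1=(1+\sigma)\psi_2$ near $0$, so $\psi_1$ and $\psi_2$ are equivalent. This is a contradiction.

By symmetry, assume $m$ is constant. With $\Delta=\|u(0)-v(0)\|$, this gives $u(x,t)\le v(x,s)+\Delta$ for all $x,t,s$. Therefore
$$u(x,t)\le u(x,0)+2\Delta,\qquad v(x,0)\le v(x,s)+2\Delta$$
for all $x,t,s$. Both amplitudes are thus at most $2\Delta$. ∎

**Proof of Theorem A.** In each class containing a nonconvergent $\psi$, choose one such $\psi$ and, by Lemma 4, a wave $u_\psi$. By Proposition 6, the open balls in $C(X)$ with centers $u_\psi(0)$ and radii $A(u_\psi)/4$ are pairwise disjoint. Since $C(X)$ is separable, there are at most countably many of them.

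For the converse, normalize $\psi_j(0)=0$. Choose continuous functions $\eta_j:\mathbb T\to[0,1]$ with disjoint supports, such that $\eta_j=1$ on an open interval $I_j$. Choose $\varepsilon_j>0$ with $|\psi_j^{-1}(\pm\varepsilon_j)|\le2^{-j}$. Let $\hat p_1$ be the truncation of $p_1$ to $[-1,1]$, and put
$$H(x,p)=(|p|-1)^++\sum_j\eta_j(x_2)\,\psi_j^{-1}(\varepsilon_j\hat p_1).$$
This Hamiltonian is continuous and coercive. Since $H(x,0)=0$, we have $c=0$. If $\zeta_j\in C_c^\infty(I_j)$ is nonzero and small in $C^1$, then $\zeta_j(x_2)\sin2\pi(x_1-\varepsilon_jt)$ is a classical nonconvergent solution of (E$_{\psi_j}$). ∎

**Proof of the Corollary.** In parts 1 and 2, distinct parameters give inequivalent maps $\psi$, so Theorem A applies.

For density in part 3, let $H=H_0+W$. Apply part 1 with $\chi\in C_c^\infty(\mathbb R)$ equal to $a^2$ near the critical value $c(W)$. The perturbation $\chi\circ H$ is $C^k$ with compact support.

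Next, let $\mathcal F_j$ be the set of $W$ for which $u_t+H_0+W=c(W)$ has a $j$-Lipschitz solution satisfying
$$\|u(t+h)-u(t)\|\ge1/j\quad\text{for all }t\ge0,$$
for some $h\in[0,j]$. Lemma 1 gives $|c(W)-c(W')|\le\sup|W-W'|$. Hence $\mathcal F_j$ is closed, by Arzelà–Ascoli and stability. By Lemma 4, $\bigcup_j\mathcal F_j$ is exactly the set where convergence fails. ∎

## 4. Fronts and trees

From now on $\psi=\mathrm{id}$. A *path* is a continuous map $\gamma:\mathbb R\to X$. The following lemma replaces the minimizing curves of the convex theory.

**Lemma 7.** *Let $w=u-v$ be the difference of two solutions on $X\times\mathbb R$. If $\mu<\inf_t\max_xw(x,t)$, there is a path with $w(\gamma(t),t)>\mu$ for all $t$.*

*Proof.* Fix $\nu$ strictly between $\mu$ and the infimum, and fix $t_0<t_1$. Let $\Omega=\{w>\nu\}\subset X\times[t_0,t_1]$. Call $(x,t)\in\Omega$ *reachable* if some continuous $\gamma:[t_0,t]\to X$ with $\gamma(t)=x$ has its graph in $\Omega$. We claim that the set $N$ of unreachable points of $\Omega$ is empty.

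Consider a relatively open box $Q=O\times J\subset\Omega$, with $O$ and $J$ connected. If $t_0\in J$, all of $Q$ is reachable. If $Q$ contains a reachable point at a time $t>t_0$, its curve is already in $Q$ at some time $t'<t$. Then every point of $Q$ later than $t'$ is reachable. Consequently $N$ is closed in $\Omega$. Moreover, if $(x,t)\in N\cap Q$, then all points of $Q$ with time at most $t$ lie in $N$.

Suppose $N\neq\emptyset$. For small $\varepsilon>0$, the supremum of $w-\varepsilon(t-t_0)$ over $N$ exceeds $\nu$, so it is attained on a compact set. Let $t_*>t_0$ be the earliest time at which it is attained, and let $K\subset X$ be the set of maximizers at that time. There are an open set $O\supset K$ and $\eta>0$ with $\overline O\times[t_*-\eta,t_*]\subset N$. On this cylinder the maximum is attained only on $K\times\{t_*\}$. This contradicts Lemma 3 and proves the claim.

We thus have curves $\gamma_n:[-n,n]\to X$ along which $w>\nu$. Passing to a subsequence, $\gamma_n(k)\to x_k$ for each $k\in\mathbb Z$. For each $k$, take $n$ large and modify $\gamma_n|_{[k,k+1]}$ near its endpoints so that it joins $x_k$ to $x_{k+1}$. By uniform continuity of $w$, this can be done keeping $w>\mu$. Concatenate these pieces. ∎

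The next lemma uses a linear penalization of time shifts, a device also found in [BS, BIM]. What matters here is the choice of the *largest* optimal shift.

**Lemma 8.** *Let $u$ be a wave, and let $\Lambda=[0,\infty)$ or $\Lambda=\{0,T,2T,\dots\}$ with $T>0$. Let $0<\mu<\sup_\Lambda d$. Then there is $h\in\Lambda$, $h>0$, with the following property. For each $r_0\in(0,h]$ there are $\delta>0$ and a path $\gamma$ such that, for all $t$,*
$$u(\gamma(t),t+h)-u(\gamma(t),t)>\mu,$$
$$\operatorname{dist}(\gamma(t),\gamma(t+r))\ge\delta\qquad\text{for all } r\in\Lambda\cap[r_0,h].$$

*Proof.* Choose $\lambda>0$ so small that $\max_{s\in\Lambda}(d(s)-\lambda s)>\mu$, and let $h$ be the largest maximizer. Then $h>0$ and $d(h)>\mu$. By maximality and compactness there is $\eta>0$ with
$$d(h+r)+d(h-r)\le2d(h)-\eta\qquad\text{for } r\in\Lambda\cap[r_0,h].$$
Put $w(x,t)=u(x,t+h)-u(x,t)$. For such $r$,
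$$\begin{aligned}w(x,t)+w(x,t+r)&=[u(x,t+h+r)-u(x,t)]+[u(x,t+h)-u(x,t+r)]\\&\le2d(h)-\eta.\end{aligned}$$
Lemma 7 gives a path along which $w>\max(\mu,d(h)-\eta/4)$. Taking $x=\gamma(t)$ above, we find
$$w(\gamma(t+r),t+r)-w(\gamma(t),t+r)\ge\eta/2.$$
Since $w$ is Lipschitz, this gives the distance bound. ∎

**Proof of Theorem B.** By Lemma 4 it suffices to exclude waves. Given a wave, apply Lemma 8 with $\Lambda=[0,\infty)$ and $r_0=h/3$. The sets
$$C_k=\gamma([kh/3,(k+1)h/3]),\qquad k\in\mathbb Z,$$
are compact and connected, with diameter at least $\delta$. Consecutive sets meet, and $C_k\cap C_{k+2}=\emptyset$.

Suppose $C_k\cap C_{k+j}\ne\emptyset$ for some $k$ and $j\ge3$, with $j$ minimal. Then $C_{k+1}$ and $C_{k+3}\cup\dots\cup C_{k+j}$ are disjoint connected sets, and each meets both $C_k$ and $C_{k+2}$. In a tree, each must contain the shortest arc from $C_k$ to $C_{k+2}$. This is impossible.

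So the infinitely many sets $C_{2k}$ are pairwise disjoint, and each has length at least $\delta$. But $X$ has finite length. ∎

## 5. The circle

Let $u$ be an $L$-Lipschitz wave on $\mathbb T$, and let $M=A(u)$. We lift functions and paths to $\mathbb R$.

### Proof of Theorem C, part 1

**Step 1: a low path and a high path.** Apply Lemma 8 with $\Lambda=[0,\infty)$, any $\mu\in(0,M)$, and $r_0=h/2$. The continuous function $\gamma(t+r)-\gamma(t)$ has constant sign on $\mathbb R\times[h/2,h]$. Subdividing time intervals gives
$$|\gamma(t+s)-\gamma(t)|\ge\delta s/h\qquad\text{for } s\ge h/2, \tag{4}$$
with increments of that same sign. In particular, $\gamma$ maps onto $\mathbb R$.

Since $\mu<M$ is arbitrary, $\sup_tu(x,t)-\inf_tu(x,t)=M$ for every $x$. The supremum is a $0$-subsolution and the infimum is a $0$-supersolution, so both are $0$-solutions. Put $w=u-\inf_tu$, so that $0\le w\le M$.

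Now fix $\mu=2M/3$, with its $h$ and $\gamma$. Reflecting $x$ if necessary, assume that the increments in (4) are positive. The reflection only changes the sign of $T$ in the conclusions.

Along $\gamma$ we have $w<M/3$, and along $t\mapsto\gamma(t-h)$ we have $w>2M/3$. These paths never meet modulo $1$. So an integer translate $\gamma^+$ of the second satisfies $\gamma<\gamma^+<\gamma+1$.

**Step 2: transforms in time.** Define
$$\Phi^+(x,a)=\max\{u(x,t)+at:\ \gamma(t)\le x\le\gamma(t)+1\},$$
$$\Phi^-(x,a)=\min\{u(x,t)+at:\ \gamma^+(t)\le x\le\gamma^+(t)+1\}.$$
The first is convex in $a$ and the second is concave.

Choose $t_x$ with $\gamma(t_x)=x$. By (4), there is $R$ such that all admissible times in both definitions lie within $R$ of $t_x$. Also $t_{x+1}-t_x$ is bounded, and $t_x\to\pm\infty$ as $x\to\pm\infty$. Thus
$$\Phi^\pm(x,a)=at_x+O(1). \tag{5}$$

From now on let $|a|<a_0:=M/(6R)$. In the definition of $\Phi^+$, we have $w<M/3$ whenever a constraint is an equality, while $w>2M/3$ at some admissible time. So both constraints are strict at every maximizer.

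Consequently, for $x'$ near $x$, maximizers for either point are admissible for the other. Hence $\Phi^+(\cdot,a)$ is $L$-Lipschitz. If $\varphi$ tests it from above, then $\varphi(x)-at$ tests $u$ from above. So $\Phi^+(\cdot,a)$ is an $a$-subsolution on $\mathbb R$. In the same way, $\Phi^-(\cdot,a)$ is an $L$-Lipschitz $a$-supersolution.

**Step 3: the effective Hamiltonian.** Let $-a_0<a<b<a_0$ and $k\in\mathbb Z$. By Lemma 1, the function $\Phi^-(x,b)-\Phi^+(x+k,a)$ has no local minimum. By (5), it tends to $+\infty$ as $x\to+\infty$. It is therefore nondecreasing, and this remains true in the limit $b\downarrow a$.

Thus the $1$-periodic function $p_a(x)=\sup_k\partial_x\Phi^+(x+k,a)$ satisfies
$$\partial_x\Phi^+(\cdot,a)\le p_a\le\partial_x\Phi^-(\cdot,a)\quad\text{a.e.}$$
Put $v_a(x)=\int_0^xp_a$. The functions $v_a-\Phi^+(\cdot,a)$ and $\Phi^-(\cdot,a)-v_a$ are nondecreasing, and their sum is bounded. So both are bounded, and the limits
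$$g^\pm(a)=\lim_{x\to+\infty}\big(\Phi^\pm(x,a)-v_a(x)\big)$$
exist.

By (5), $at_x=v_a(1)x+O(1)$ for every $a$. Hence there is $T>0$ with
$$t_x=Tx+O(1),\qquad\gamma(t)=t/T+O(1),\qquad v_a(x+1)=v_a(x)+Ta. \tag{6}$$
Moreover, locally uniformly in $x$,
$$v_a(x)+g^\pm(a)=\lim_{k\to+\infty}\big(\Phi^\pm(x+k,a)-kTa\big). \tag{7}$$
By stability, $v_a$ is an $a$-solution. Together with (6), this says that $\overline H(Ta)=a$ for $|a|<a_0$.

We record another consequence for later use. The left side of (7) is convex in $a$ for the sign $+$ and concave for the sign $-$. Taking $x=0$ shows the same for $g^\pm$. So $g=g^+-g^-$ is convex, and
$$a\mapsto g(a)\pm v_a(x)\quad\text{are both convex, for every }x. \tag{8}$$

**Step 4: periodicity.** Suppose $d(T)>0$. Apply Lemma 8 with $\Lambda=\{0,T,2T,\dots\}$ and $r_0=T$. We obtain a path $\xi$ and constants $\mu',\delta'>0$ with
$$w(\xi(t),t)<M-\mu',\qquad|\xi(t+T)-\xi(t)-1|\ge\delta'\quad\text{for all }t.$$
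The last difference has constant sign, so $\xi(t)-t/T$ is unbounded.

On the other hand, $\max_xw(x,t)$ is nonincreasing and almost periodic, so it equals $M$ for all $t$. Lemma 7 gives a path along which $w>\max(M-\mu',M/3)$. This path meets no integer translate of $\xi$ or of $\gamma$. Hence $\xi-\gamma$ is bounded, which contradicts (6).

Thus $d(T)\le0$, and for $n\ge1$,
$$0\le u(t)-u(t+T)\le u(t)-u(t+nT).$$
By precompactness of the translates, the right side is arbitrarily small for suitable $n$. So $u$ is $T$-periodic.

Finally, let $\tilde u$ be any nonconvergent solution, and let $U$ be a wave obtained from it by Lemma 4. Since $\overline H$ determines $T$, the wave $U$ is $T$-periodic. We may assume $t_n\to s$ modulo $T$. Then $\|\tilde u(t)-U(t-s)\|$ is nonincreasing and tends to $0$ along $t_n$. This proves part 1. ∎

### Proof of Theorem C, part 2: necessity

Let $H\in C^2$, and keep the notation above.

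**Step 1: $p_a(x)$ is continuous.** Let $K>0$ bound $|H_x|$ for $|p|\le L$. Then $v_a(\cdot+s)$ is an $(a+K|s|)$-subsolution. If $a+K|s|<b$, the function $v_b-v_a(\cdot+s)$ has no local minimum and tends to $+\infty$ at $+\infty$, so it is nondecreasing. Hence
$$p_a(y)\le p_b(x)\quad\text{for a.e. }(x,y)\text{ with }K|x-y|<b-a. \tag{9}$$

Fix $a$, a small $r>0$, and an interval $I=(x_1,x_2)$ of length $r/K$. Let $|a'-a|\le r$. By (9), almost all values of $p_{a'}$ on $I$ lie between the averages over $I$ of $p_{a-2r}$ and $p_{a+2r}$. These averages differ by
$$K\,(q_r(x_2)-q_r(x_1)),\qquad\text{where } q_r=(v_{a+2r}-v_{a-2r})/r. \tag{10}$$

By (8), two forward difference quotients of $a\mapsto v_a(x)$ at $a$ differ by no more than the corresponding quotients of $g$. The same holds for backward quotients. So the Lipschitz functions $q_r$ converge uniformly on $\mathbb R$ as $r\downarrow0$. It follows that (10) tends to $0$, uniformly in $I$.

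Therefore $p_a(x)$ has a jointly continuous representative $P(x,a)$. It satisfies both identities in (2), and it is strictly increasing in $a$.

**Step 2: the Hamiltonian flow.** The graphs $\Gamma_a$ of $P(\cdot,a)$ fill an open annulus $\mathcal A$, on which $H_p\ge0$. Each $\Gamma_a=\mathcal A\cap\{H=a\}$ is compact, so it is invariant under the flow $\dot x=H_p$, $\dot p=-H_x$.

By Sard's theorem, regular values $a$ are dense. For these, $\Gamma_a$ is a periodic orbit. Its period is the derivative of the area $\int_0^1P(x,a)\,dx$, namely $T$. By continuity,
$$\text{the lifted time-$T$ map equals }(x,p)\mapsto(x+1,p)\text{ on all of }\mathcal A. \tag{11}$$
In particular, $\mathcal A$ contains no equilibrium.

**Step 3: $H_p>0$ on $\mathcal A$.** Suppose $H_p$ vanishes somewhere on $\Gamma_{a_1}$. By (11), there is $x_1$ with $H_p(x_1,P(x_1,a_1))>0$. For $a$ near $a_1$, let $(\mathsf x,\mathsf p)(t,a)$ be the trajectory starting at $(x_1,P(x_1,a))$. It is $C^1$ in $(t,a)$, with Jacobian
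$$\mathsf x_t\mathsf p_a-\mathsf x_a\mathsf p_t=\partial_a\big[H(\mathsf x,\mathsf p)\big]=1. \tag{12}$$

Since $\Gamma_a$ is a graph without equilibria, $\mathsf x(\cdot,a)$ is strictly increasing. Its inverse $\tau(x,a)$ is jointly continuous. Computing the area between two graphs by means of (12), we get
$$\tau(x,a)=\partial_a\big(v_a(x)-v_a(x_1)\big).$$
So (8) gives $|\tau(x,b)-\tau(x,a)|\le2|g'(b)-g'(a)|$, where $g'$ is the right derivative.

Where $\mathsf x_t>0$, we have $\tau_a=-\mathsf x_a/\mathsf x_t$. For each $a$, such times $t$ are dense. Hence, for almost every $a$,
$$|\mathsf x_a(t,a)|\le2g''(a)\,\mathsf x_t(t,a)\qquad\text{for all }t.$$

Choose $t_1$ with $\mathsf x_t(t_1,a_1)=0$. By (12), $\mathsf x_a(t_1,a_1)\ne0$. Also $\mathsf x_t(t_1,a)=O(|a-a_1|)$, because $\mathsf x_t=H_p(\mathsf x,\mathsf p)$ is $C^1$. So there is $\kappa>0$ with $g''(a)\ge\kappa/|a-a_1|$ for almost every $a$ near $a_1$. This is impossible, since the derivative of the monotone function $g'$ is locally integrable.

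Thus $H_p>0$ on $\mathcal A$, and $P\in C^2$ by the implicit function theorem. ∎

### Proof of Theorem C, part 2: sufficiency

Assume (2), and put $V(x,a)=\int_0^xP(y,a)\,dy$. Then $V(x+1,a)=V(x,a)+Ta$. So $V_{aa}$ is periodic in $x$, and it is bounded for $a$ near $0$.

Let $f(s)=\varepsilon\sin(2\pi s/T)$ and $a(s)=-f'(s)$. For small $\varepsilon>0$, the equation
$$t=s+V_a(x,a(s))$$
defines a $C^1$ function $s(x,t)$ on $\mathbb R^2$. Set
$$u(x,t)=f(s)+V(x,a(s))-a(s)(t-s).$$
The derivative of the right side with respect to $s$ vanishes. Hence $u_t=-a(s)$ and $u_x=P(x,a(s))$, so $u$ is a classical solution.

Replacing $s$ by $s+T$ gives $u(x,t+T)=u(x,t)$. Replacing $x$ by $x+1$ at fixed $s$ gives $u(x+1,t+T)=u(x,t)$. Thus $u$ is a solution on $\mathbb T$. Since $u(0,t)=f(t)$, it does not converge. ∎

### Proof of Theorem C, part 3

Suppose (E) is not convergent.

If $H$ is real-analytic, its flow is analytic, and it is complete by coercivity. So the identity (11) extends from $\mathcal A$ to the whole phase space. But a minimum point of $H$ is an equilibrium, which contradicts this identity.

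If $H\in C^2$, then $P(\cdot,c)$ has mean zero, so it vanishes at some $x_0$. Differentiating (2) in $a$ gives $H_pP_a=1$, so $H_p(x_0,0)\neq0$. Hence $H_p(x,0)\equiv0$ is impossible. ∎

## References

[BIM] G. Barles, H. Ishii, H. Mitake, *A new PDE approach to the large time asymptotics of solutions of Hamilton–Jacobi equations*, Bull. Math. Sci. 3 (2013); arXiv:1210.7220.

[BM] G. Barles, H. Mitake, *A PDE approach to large-time asymptotics for boundary-value problems for nonconvex Hamilton–Jacobi equations*, Comm. PDE 37 (2012); arXiv:1012.0688.

[BS] G. Barles, P. E. Souganidis, *On the large time behavior of solutions of Hamilton–Jacobi equations*, SIAM J. Math. Anal. 31 (2000).

[BR] P. Bernard, J.-M. Roquejoffre, *Convergence to time-periodic solutions in time-periodic Hamilton–Jacobi equations on the circle*, Comm. PDE 29 (2004).

[Bo] J.-M. Bony, *Principe du maximum, inégalité de Harnack et unicité du problème de Cauchy pour les opérateurs elliptiques dégénérés*, Ann. Inst. Fourier 19 (1969).

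[DaS] C. M. Dafermos, M. Slemrod, *Asymptotic behavior of nonlinear contraction semigroups*, J. Funct. Anal. 13 (1973).

[DS] A. Davini, A. Siconolfi, *A generalized dynamical approach to the large time behavior of solutions of Hamilton–Jacobi equations*, SIAM J. Math. Anal. 38 (2006).

[F] A. Fathi, *Sur la convergence du semi-groupe de Lax–Oleinik*, C. R. Acad. Sci. Paris 327 (1998).

[IM] C. Imbert, R. Monneau, *Flux-limited solutions for quasi-convex Hamilton–Jacobi equations on networks*, Ann. Sci. Éc. Norm. Supér. 50 (2017).

[LPV] P.-L. Lions, G. Papanicolaou, S. R. S. Varadhan, *Homogenization of Hamilton–Jacobi equations*, unpublished (1987).

[LS] P.-L. Lions, P. E. Souganidis, *Well posedness for multi-dimensional junction problems with Kirchoff-type conditions*, arXiv:1704.04001.

[NR] G. Namah, J.-M. Roquejoffre, *Remarks on the long time behaviour of the solutions of Hamilton–Jacobi equations*, Comm. PDE 24 (1999).

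[Pa] E. Yu. Panov, *On almost periodic viscosity solutions to Hamilton–Jacobi equations*, arXiv:1707.00145.

[Po] M. Pozza, *Large time behavior of solutions to Hamilton–Jacobi equations on networks*, arXiv:2303.03872.

[T] H. V. Tran, *Representation formulas and large time behavior for solutions to some nonconvex Hamilton–Jacobi equations*, arXiv:2505.01377.
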